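\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{\Large Hyperinvariant subspaces and wave operators for perturbations of normal operators beyond the trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be a bounded normal operator in a separable Hilbert space, and let $1<p<2$. Suppose that $N$ cannot be made diagonal by a perturbation from the Schatten class $\Sch_p$. We prove that for every $K\in\Sch_p$ the operator $A=N+K$ has a nontrivial hyperinvariant subspace and an incomplete system of root vectors. No smoothness of $K$ is required, and the spectrum of $N$ may have interior points. If $N$ has a nonzero part that is absolutely continuous with respect to area, the same holds whenever $\sum s_n(K)\,n^{-1/2}<\infty$. If $A$ is normal as well, then under this last condition the wave operators exist as strong limits and are complete. This settles the two-dimensional case left open in Voiculescu's theorem on wave operators for commuting self-adjoint operators.
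\end{abstract}

\begin{center}
$\S 1.$ {\bf Introduction}
\end{center}

The invariant subspace problem for compact perturbations $A=N+K$ of a normal operator $N$ has been studied for more than half a century. If the spectrum $\sigma(N)$ lies on a smooth arc, the answer is positive for $K$ in any Schatten class $\Sch_p$, $p<\infty$; see \cite[Ch.~6]{RR}. For a general spectrum even the case of rank one, raised by Halmos \cite{H} and, for diagonal $N$, by Pearcy \cite[Problem K]{P}, stayed open until recently. This paper concerns perturbations outside the trace class. Throughout, $H$ is a separable infinite-dimensional complex Hilbert space and all operators are bounded.

Hyperinvariant subspaces were found under summability conditions on $K$ in \cite{FJKP,FX,Kl,GG1,GG2}, and smooth perturbations were analysed in \cite{Y,PY}. The problems of Halmos and Pearcy were solved by Guo, Jiang, Wang and Zhu \cite{GJWZ}.
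\smallskip

{\bf Theorem A.} {\sl Every trace class perturbation of a subnormal (in particular, of a normal) operator has a nontrivial closed invariant subspace.}
\smallskip

We know of no comparable result for arbitrary $K\in\Sch_p$ with $p>1$, even when $N$ is multiplication by $z$ in $L^2$ of a disc.

Much more is known when the perturbed operator is normal too. Let $E$ be the spectral measure of $N$, put $e_x(\delta)=(E(\delta)x,x)$, and let $B(z,t)$ be the closed disc with centre $z$ and radius $t$. An operator is called diagonal if it has an orthonormal basis of eigenvectors. Every normal operator is diagonal modulo $\Sch_2$ \cite{V1}. For smaller exponents there is the following criterion of Xia \cite{X}.
\smallskip

{\bf Theorem B.} {\sl Let $1<p<\infty$. A normal operator $N$ is the sum of a diagonal operator and an operator from $\Sch_p$ if and only if for every $h\in H$
\begin{equation}\label{wolff}
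\int_0^1\left(\frac{e_h(B(z,t))}{t^p}\right)^{1/(p-1)}\frac{dt}{t}=\infty
\quad\text{for $e_h$-almost all } z.
\end{equation}}

Let $s_n(K)$ be the singular numbers of $K$. The Lorentz ideal $\Sch_{p,1}$ is defined by the condition
$$
\|K\|_{p,1}=\sum_{n\geqslant1}s_n(K)\,n^{1/p-1}<\infty .
$$
It contains $\Sch_s$ for all $s<p$. Wave operators for commuting tuples were studied by Voigt \cite{Vg}, and Voiculescu \cite{V1} obtained the following analogue of the Kato--Rosenblum theorem.
\smallskip

{\bf Theorem C.} {\sl Let $\tau$ and $\tau'$ be two $n$-tuples of commuting self-adjoint operators whose components differ by operators from $\Sch_{n,1}$. Then their absolutely continuous parts (with respect to Lebesgue measure in $\mathbb R^n$) are unitarily equivalent. Let, in addition, $n\geqslant3$, and let $\omega_m$ be smooth unimodular functions such that $\omega_m(\tau)$ and $\omega_m(\tau')$ tend weakly to zero on the respective absolutely continuous subspaces. Then $\omega_m(\tau')^*\omega_m(\tau)$ converges strongly on the absolutely continuous subspace of $\tau$.}
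\smallskip

Whether the strong limit exists for $n=2$, that is, for normal operators, was left open; see the survey \cite{V2}.

We first solve the hyperinvariant subspace problem for $\Sch_p$-perturbations of all normal operators that are not diagonal modulo $\Sch_p$. We then treat the endpoint ideal $\Sch_{2,1}$ and deduce the missing case of Theorem C. Denote by $H_{ac}(N)$ the subspace of vectors $x$ for which $e_x$ is absolutely continuous with respect to area. The results are as follows.
\smallskip

{\bf Theorem 1.} {\sl Let $1<p<2$, and let $N$ be a normal operator that is not the sum of a diagonal operator and an operator from $\Sch_p$. Then for every $K\in\Sch_p$ the operator $A=N+K$ has a nontrivial hyperinvariant subspace, and the root vectors of $A$ are not complete in $H$.}
\smallskip

{\bf Theorem 2.} {\sl Let $1<p\leqslant2$, and let $N$ be a normal operator such that, for some vector $h\ne0$,
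\begin{equation}\label{frost}
e_h(B(z,t))\leqslant Ct^p,\qquad z\in\mathbb C,\ t>0.
\end{equation}
Then both conclusions of Theorem 1 hold for every $K\in\Sch_{p,1}$. In particular, they hold if $H_{ac}(N)\neq\{0\}$ and $K\in\Sch_{2,1}$.}
\smallskip

{\bf Theorem 3.} {\sl Let $N$ and $A$ be normal operators with $A-N\in\Sch_{2,1}$. Let $\omega_m$ be unimodular Borel functions on $\mathbb C$ such that $\omega_m(N)\to0$ weakly on $H_{ac}(N)$. Then the limit
\begin{equation}\label{wave}
Wx=\lim_{m\to\infty}\omega_m(A)^*\omega_m(N)x,\qquad x\in H_{ac}(N),
\end{equation}
exists in norm and does not depend on the sequence $\{\omega_m\}$. The operator $W$ maps $H_{ac}(N)$ isometrically onto $H_{ac}(A)$, and $AW=WN$.}
\smallskip

The incompleteness statement of Theorem 1 clearly fails for every $N$ excluded there, so it characterizes the operators that are not diagonal modulo $\Sch_p$. By \cite{BV}, a normal operator is diagonal modulo every symmetrically normed ideal not contained in $\Sch_{2,1}$. Hence no such ideal can replace $\Sch_{2,1}$ in Theorem 3 or in the incompleteness statement of Theorem 2. Theorem 1 reduces the invariant subspace problem for $\Sch_p$-perturbations of normal operators, $p>1$, to the case of diagonal $N$. That case is not settled here.

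Our starting point is the method of Motovilov and Shkalikov \cite{MS} for self-adjoint operators with spectral gaps. They estimate the resolvent along contours on individual vectors $x$ rather than in norm. The spectral theorem turns the resulting sums and integrals into integrals of bounded functions with respect to $e_x$. A finite-rank part, which is not small, is split off and handled separately. In our setting there are no gaps through which to draw a contour, and we replace arc length by a measure carried by the spectrum itself.

Several other known ideas enter the proofs. The estimate in Step 2 is a form of Kato smoothness \cite{Ka}. It rests on a Schatten class bound for the Cauchy kernel between two measures; for one measure such bounds go back to \cite{DV,X}, and for the splitting of the kernel compare \cite{JW}. Steps 5 and 6 use the commutator equation of Friedrichs \cite{Fr}. Perturbation matrices defined on a planar spectrum appear, for smooth perturbations, in \cite{Y,PY}.

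\begin{center}
$\S 2.$ {\bf Definitions and auxiliary propositions}
\end{center}

A closed subspace is {\it hyperinvariant} for $A$ if it is invariant under every operator commuting with $A$. It is {\it nontrivial} if it differs from $\{0\}$ and $H$.

Let $\nu\neq0$ be a finite Borel measure on $\mathbb C$ with compact support and without atoms. We call a bounded linear map $X:L^\infty(\nu)\to H$ an {\it eigenoperator} of $A$ if it has the following properties.
\begin{enumerate}
\item[({\it a})] For every $y\in H$ there is $g_y\in L^1(\nu)$ such that $(Xf,y)=\int fg_y\,d\nu$ for all $f$.
\item[({\it b})] $AXf=X(\mu f)$ for all $f$, where $\mu$ is the independent variable.
\item[({\it c})] If $\nu(\delta)>0$, then $Xf\ne0$ for some $f$ vanishing outside $\delta$.
\end{enumerate}

The first proposition is a version of the standard argument with local spectral subspaces; see \cite[Proposition 2.5.1]{LN} and \cite{GG1}.
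\smallskip

{\bf Proposition 1.} {\sl If $A$ and $A^*$ both have eigenoperators, then $A$ has a nontrivial hyperinvariant subspace and its root vectors are not complete.}
\smallskip

{\it Proof.} Let $X$, $X'$ be the eigenoperators and $\nu$, $\nu'$ their measures. Since there are no atoms, we can find closed discs $\delta$, $\delta'$ with $\nu(\delta)>0$ and $\nu'(\delta')>0$ such that $\delta$ does not meet $\{z:\bar z\in\delta'\}$. Choose $f$, $f'$ vanishing outside $\delta$, $\delta'$ respectively, with $x=Xf\neq0$ and $y=X'f'\neq0$. The functions
$$
x(z)=X\bigl(f/(\mu-z)\bigr),\qquad y(z)=X'\bigl(f'/(\mu-z)\bigr)
$$
are holomorphic outside $\delta$ and $\delta'$ respectively. They satisfy $(A-z)x(z)=x$ and $(A^*-z)y(z)=y$.

If $T$ commutes with $A$, then $(Tx(z),y)=(Tx,y(\bar z))$ wherever both sides are defined. The two sides therefore define an entire function. It vanishes at infinity, so it is zero. Since $-zx(z)\to x$ as $z\to\infty$, we get $(Tx,y)=0$. Thus the closure of $\{Tx:\ TA=AT\}$ is a hyperinvariant subspace that contains $x$ and is orthogonal to $y$.

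If $(A-\lambda)^ku=0$ and $g_u$ is the function from ({\it a}) for $X'$, then ({\it b}) gives $(\mu-\bar\lambda)^kg_u=0$. Hence $g_u=0$ almost everywhere, and $u\perp y$. $\square$
\smallskip

{\bf Proposition 2.} {\sl Let $S(\mu)$ be compact operators and $b(\mu)$ vectors in a separable Hilbert space $\mathcal K$, both weakly measurable in $\mu$. Then there are measurable functions $a(\mu)\in\mathbb C$ and $c(\mu)\in\mathcal K$ such that
\begin{equation}\label{lin}
c(\mu)+S(\mu)c(\mu)=a(\mu)b(\mu),\qquad |a(\mu)|^2+\|c(\mu)\|^2=1 .
\end{equation}}

{\it Proof.} By the Fredholm alternative, the operator $L(\mu):(a,c)\mapsto c+S(\mu)c-ab(\mu)$ has a nonzero kernel. The orthogonal projection onto this kernel is the strong limit of $(1+nL(\mu)^*L(\mu))^{-1}$, so it is measurable. Apply it to the first vector of a fixed orthonormal basis of $\mathbb C\oplus\mathcal K$ that it does not annihilate, and normalize. $\square$
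\smallskip

We write $B_k(z)=B(z,2^{-k})$ for $k=0,1,\dots$.
\smallskip

{\bf Proposition 3.} {\sl Let $\nu$ be a probability measure and $\eta$ a finite positive measure on $\mathbb C$. For $\mu\in\supp\nu$ put $m_\eta(\mu)=\sup_k\eta(B_k(\mu))/\nu(B_k(\mu))$. Then
$$
\nu\{m_\eta\geqslant t\}\leqslant C\,\eta(\mathbb C)/t,\qquad
\int m_\eta^{1/p}\,d\nu\leqslant C_p\,\eta(\mathbb C)^{1/p}\quad(p>1),
$$
where $C$ is an absolute constant and $C_p$ depends only on $p$.}
\smallskip

The first estimate is the maximal inequality that follows from the Besicovitch covering theorem \cite[Theorem 2.19]{Ma}. The second is obtained by integrating $\min\{1,C\eta(\mathbb C)/t\}$ against $d(t^{1/p})$.

We also need the simplest double operator integrals (see \cite{BS}). For $\psi\in C_c^\infty(\mathbb C)$ write $\psi(z)=\int\widehat\psi(\xi)e^{i\re(\bar\xi z)}d\xi$, where $d\xi$ is area. For a compact operator $D$ put
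$$
\psi\circ D=\int\widehat\psi(\xi)\,e^{i\re(\bar\xi N)}\,D\,e^{-i\re(\bar\xi N)}\,d\xi .
$$

{\bf Proposition 4.} {\sl The operator $\psi\circ D$ is compact, $\|\psi\circ D\|\leqslant\|\widehat\psi\|_{L^1}\|D\|$, and
$$
N(\psi\circ D)-(\psi\circ D)N=(z\psi)\circ D,\qquad
E(\delta)(\psi\circ D)E(\delta')=\psi\circ\bigl(E(\delta)DE(\delta')\bigr).
$$
The last operator is zero if $\psi=0$ on $\delta-\delta'$. If $\psi=1$ on $\sigma(N)-\sigma(N)$, then $\psi\circ D=D$.}
\smallskip

{\it Proof.} The integrand is compact and norm continuous, which gives the first two statements. In the Hilbert space $\Sch_2$, left and right multiplication by $N$ are commuting normal operators. Their joint spectral projection for $\delta\times\delta'$ is $D\mapsto E(\delta)DE(\delta')$, and $D\mapsto\psi\circ D$ is the function $\psi(\lambda-\mu)$ of this pair. This proves the other statements for $D\in\Sch_2$. They extend to compact $D$ by continuity. $\square$

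\begin{center}
$\S 3.$ {\bf Proofs of the main theorems}
\end{center}

The argument is divided into seven steps. Steps 1--3 give Theorem 1, Steps 4--6 give Theorem 2, and Step 7 gives Theorem 3. The letter $C$ denotes constants that may depend on $p$ and on the measure $\nu$ chosen below. The norm in $\Sch_q$ is written $\|\cdot\|_q$.
\smallskip

{\it Step 1.} The hypotheses of Theorems 1 and 2 are preserved when $N$, $K$ are replaced by $N^*$, $K^*$. By Proposition 1 it is therefore enough to construct an eigenoperator of $A$. Multiplying $N$ and $K$ by a constant, we assume from now on that $\|N\|\leqslant1/64$.

We shall fix a unit vector $h$ and put $\nu=e_h$. The map $Jf=f(N)h$ is an isometry of $L^2(\nu)$ into $H$, and $NJf=J(\mu f)$.

Assume the hypotheses of Theorem 1, and let $q=p/(p-1)>2$. By Theorem B there is a vector $h_0$ for which the integral in \eqref{wolff} converges on a set of positive $e_{h_0}$-measure. Convergence of this integral is equivalent to convergence of $\sum_k2^{kq}e_{h_0}(B_k(z))^{q-1}$. Take a compact set $\delta$ with $e_{h_0}(\delta)>0$ on which this sum is bounded, and let $h=E(\delta)h_0/\|E(\delta)h_0\|$. Put
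$$
\theta_k(z)=2^k\nu(B_k(z)),\qquad U_k(z)=\sum_{l\geqslant k}\theta_l(z).
$$
Then $\sum_k2^k\theta_k(z)^{q-1}$ is bounded on $\supp\nu$. In particular, $\nu$ has no atoms.

This sum is in fact bounded on $\mathbb C$. Indeed, $\theta_0\leqslant1$, and if $z'$ is a point of $\supp\nu$ nearest to $z$, then $\theta_k(z)\leqslant2\theta_{k-1}(z')$ for $k\geqslant1$. Next,
$$
2^{k/(q-1)}U_k=\sum_{j\geqslant0}2^{-j/(q-1)}\cdot2^{(k+j)/(q-1)}\theta_{k+j},
$$
so the triangle inequality in $\ell^{q-1}$ gives
\begin{equation}\label{U}
\sum_{k\geqslant0}2^kU_k(z)^{q-1}\leqslant C,\qquad z\in\mathbb C.
\end{equation}
It follows that $\int|\lambda-\mu|^{-1}d\nu(\mu)\leqslant2U_0(\lambda)\leqslant C$ for $\lambda\in\sigma(N)$. By Fubini's theorem, for any $u,y\in H$ the integral
$$
R(\mu;u,y)=\int\frac{d(E(\lambda)u,y)}{\lambda-\mu}
$$
converges absolutely for $\nu$-almost all $\mu$. It takes the place of $((N-\mu)^{-1}u,y)$ on the spectrum.
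\smallskip

{\it Step 2.} Define $r$ by $1/r=1/p-1/2$, so that $1/q+1/r=1/2$. Let $\{u_n\}$ be an orthonormal system and let $\beta=\{\beta_n\}\in\ell^r$ be nonnegative. We claim that
\begin{equation}\label{smooth}
\int\Bigl(\sum_n\beta_n^2\,|R(\mu;u_n,y)|^2\Bigr)^{1/2}d\nu(\mu)\leqslant C\|\beta\|_{\ell^r}\|y\|,\qquad y\in H.
\end{equation}

Let $\|y\|=1$ and $e=e_y$. Then $m_e\geqslant1$ on $\supp\nu$. By Proposition 3 the sets $Y_j=\{2^{j-1}\leqslant m_e<2^j\}$, $j\geqslant1$, cover $\supp\nu$ up to a null set, and $\nu(Y_j)\leqslant C2^{-j}$. Fix $j$, and let $V:L^2(e)\to L^2(Y_j,\nu)$ be the integral operator with kernel $(\lambda-\mu)^{-1}$. We show that
\begin{equation}\label{V}
\|V\|_q\leqslant C\,2^{j(1/2-1/q)}.
\end{equation}

The diagonal $\lambda=\mu$ is a null set for $e\times\nu$. Off the diagonal, define $k=k(\lambda,\mu)$ by $2^{-k-1}<|\lambda-\mu|\leqslant2^{-k}$, and put
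$$
\gamma(\lambda,\mu)=\max\{U_k(\lambda),U_k(\mu)\}.
$$
For $t>0$ write $V=V_t'+V_t''$ by restricting the kernel to $\{\gamma>t\}$ and to $\{\gamma\leqslant t\}$ respectively. For any $z$, the sum of $\theta_k(z)$ over those $k$ for which $U_k(z)\leqslant t$ is at most $t$. Also, $e(B_k(\mu))\leqslant2^j\nu(B_k(\mu))$ for $\mu\in Y_j$. Hence
$$
\int_{\gamma\leqslant t}\frac{d\nu(\mu)}{|\lambda-\mu|}\leqslant2t,\qquad
\int_{\gamma\leqslant t}\frac{de(\lambda)}{|\lambda-\mu|}\leqslant2^{j+1}t\quad(\mu\in Y_j),
$$
and the Schur test gives $\|V_t''\|\leqslant2^{j/2+1}t$.

For the other part we use $4^k\nu(B_k(z))\leqslant2^kU_k(z)$ and \eqref{U}:
\begin{align*}
\int_0^\infty\|V_t'\|_2^2\,t^{q-3}dt
&=\frac1{q-2}\int_{Y_j}\int\frac{\gamma(\lambda,\mu)^{q-2}}{|\lambda-\mu|^2}\,de(\lambda)\,d\nu(\mu)\\
&\leqslant C\int\sum_k2^kU_k(\lambda)^{q-1}de(\lambda)
+C2^j\int_{Y_j}\sum_k2^kU_k(\mu)^{q-1}d\nu(\mu)\\
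&\leqslant C\bigl(1+2^j\nu(Y_j)\bigr)\leqslant C.
\end{align*}
Let $n(s)$ be the number of singular numbers of $V$ greater than $s$. By the bound for $V_t''$, the number $n(2^{j/2+2}t)$ does not exceed the number of singular numbers of $V_t'$ greater than $2^{j/2+1}t$. The latter is at most $2^{-j}t^{-2}\|V_t'\|_2^2$. Therefore
$$
\|V\|_q^q=q\int_0^\infty n(s)s^{q-1}ds\leqslant C\,2^{j(q/2-1)}\int_0^\infty\|V_t'\|_2^2\,t^{q-3}dt,
$$
which proves \eqref{V}.

Let $J_y:L^2(e)\to H$ be the isometry $f\mapsto f(N)y$. Then $d(E(\lambda)u,y)=(J_y^*u)(\lambda)\,de(\lambda)$, so $R(\cdot\,;u,y)=VJ_y^*u$ on $Y_j$. With $G=\sum\beta_n(\cdot,u_n)u_n$, H\"older's inequality for Schatten norms gives
$$
\int_{Y_j}\sum_n\beta_n^2|R(\mu;u_n,y)|^2d\nu=\|VJ_y^*G\|_2^2\leqslant\|V\|_q^2\,\|\beta\|_{\ell^r}^2.
$$
Thus the part of the integral in \eqref{smooth} over $Y_j$ is at most
$$
\nu(Y_j)^{1/2}\|V\|_q\|\beta\|_{\ell^r}\leqslant C2^{-j/q}\|\beta\|_{\ell^r}.
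$$
Summing over $j$, we obtain \eqref{smooth}.
\smallskip

{\it Step 3.} Let $K=\sum s_n(\cdot,v_n)u_n$ be the Schmidt expansion. Put $\alpha_n=s_n^{p/2}$ and $\beta_n=s_n^{1-p/2}$, so that $\alpha\in\ell^2$, $\beta\in\ell^r$ and $s_n=\alpha_n\beta_n$. By \eqref{smooth}, the formula
$$
\Phi_y(\mu)=\{\beta_nR(\mu;u_n,y)\}_n
$$
defines a bounded conjugate-linear map $y\mapsto\Phi_y$ from $H$ to $L^1(\nu;\ell^2)$. Consider the matrix and the vector
$$
S(\mu)=\{\alpha_i\beta_nR(\mu;u_n,v_i)\}_{i,n},\qquad
b(\mu)=\bigl\{\alpha_i\overline{(J^*v_i)(\mu)}\bigr\}_i .
$$
Since $\int\|b\|^2d\nu\leqslant\|\alpha\|_{\ell^2}^2$, we have $b(\mu)\in\ell^2$ almost everywhere. The $i$-th row of $S(\mu)$ is $\alpha_i\Phi_{v_i}(\mu)$. Apply \eqref{smooth} to $y=\sum_{i\leqslant l}\pm\alpha_iv_i$ and average over the signs. Khintchine's inequality for vectors in a Hilbert space gives, as $l\to\infty$,
$$
\int\|S(\mu)\|_2\,d\nu(\mu)\leqslant C\|\alpha\|_{\ell^2}\|\beta\|_{\ell^r}.
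$$
So $S(\mu)$ is a Hilbert--Schmidt operator in $\ell^2$ for almost all $\mu$.

Take a solution $a$, $c=\{c_n\}$ of \eqref{lin}, and define $X$ by
\begin{equation}\label{X}
(Xf,y)=\int f(\mu)\Bigl[a(\mu)\overline{(J^*y)(\mu)}-\sum_nc_n(\mu)\beta_nR(\mu;u_n,y)\Bigr]d\nu(\mu).
\end{equation}
By \eqref{smooth}, $X:L^\infty(\nu)\to H$ is bounded and has property ({\it a}). For $y=v_i$, equation \eqref{lin} gives
\begin{equation}\label{coef}
\alpha_i(Xf,v_i)=\int fc_i\,d\nu,
\end{equation}
whence
$$
(KXf,y)=\int f\sum_nc_n\beta_n(u_n,y)\,d\nu .
$$
Now $J^*N^*y=\bar\mu J^*y$ and $R(\mu;u,N^*y)=(u,y)+\mu R(\mu;u,y)$ almost everywhere. Replacing $y$ by $N^*y$ in \eqref{X}, we find
$$
(NXf,y)=(X(\mu f),y)-\int f\sum_nc_n\beta_n(u_n,y)\,d\nu .
$$
The sum of the last two identities is property ({\it b}).

Finally, suppose that $Xf=0$ for all $f$ vanishing outside $\delta$. By \eqref{coef}, $c=0$ almost everywhere on $\delta$, and so $|a|=1$ there. Then $0=X1_\delta=J(a1_\delta)$, which means that $\nu(\delta)=0$. This is property ({\it c}), and Theorem 1 is proved.
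\smallskip

{\it Step 4.} We turn to Theorem 2. Now $\nu=e_h$, where $h$ is a unit vector satisfying \eqref{frost}; again $\nu$ has no atoms. Vectors $h\in H_{ac}(N)$ for which $e_h$ has a bounded density satisfy \eqref{frost} with $p=2$, and they are dense in $H_{ac}(N)$. So the last sentence of the theorem follows from the rest.

For $\mu\in\sigma(N)$ put $P_k=P_k(\mu)=E(B_k(\mu))$, and note that $P_0=1$. For an operator $L$ define
$$
\rho_k(L,\mu)=\sum_{l\geqslant0}2^{(k+l)/2}\|P_kLP_l\|,\qquad
[L]_\mu=\sum_{k\geqslant0}\rho_k(L,\mu).
$$
These are Borel functions of $\mu$ with values in $[0,\infty]$. We prove that
\begin{equation}\label{dini}
\int[L]_\mu\,d\nu(\mu)\leqslant C\|L\|_{p,1},\qquad L\in\Sch_{p,1}.
\end{equation}

First let $L$ have rank at most $n$ and norm at most $1$. Let $\Pi$ be the orthogonal projection onto the sum of the ranges of $L$ and $L^*$, so that $L=\Pi L\Pi$. The measure $\eta(\delta)=\|E(\delta)\Pi\|_2^2$ has mass at most $2n$. By \eqref{frost},
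$$
\|P_k\Pi\|^2\leqslant\min\{1,\ Cm_\eta(\mu)2^{-kp}\}.
$$
Since $p>1$, summing two geometric series gives
$$
[L]_\mu\leqslant\Bigl(\sum_k2^{k/2}\|P_k\Pi\|\Bigr)^2\leqslant Cm_\eta(\mu)^{1/p}.
$$
By Proposition 3, $\int[L]_\mu d\nu\leqslant Cn^{1/p}$.

For general $L$, the Schmidt expansion gives $L=\sum_n(s_n-s_{n+1})L^{(n)}$, where $s_n=s_n(L)$ and $L^{(n)}$ has rank at most $n$ and norm at most $1$. Now \eqref{dini} follows from $\sum(s_n-s_{n+1})n^{1/p}\leqslant\|L\|_{p,1}$.
\smallskip

{\it Step 5.} Let $F\subset\sigma(N)$ be a nonempty compact set. Call $L$ {\it regular on} $F$ if the series $\sum_k\rho_k(L,\mu)$ converges uniformly on $F$ to a bounded function. If $L$ is regular on $F$, so is $LE(F)$. Let $\mathfrak A$ be the set of compact operators $D$ that are regular on $F$ and satisfy $D=DE(F)$. It is a Banach space with the norm
$$
\|D\|_{\mathfrak A}=\sup_{\mu\in F}[D]_\mu\geqslant\|D\|.
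$$
For $D\in\mathfrak A$ we construct a compact operator $\Gamma(D)$, linear in $D$, such that
\begin{equation}\label{Gamma}
N\Gamma(D)-\Gamma(D)N=D,\qquad \Gamma(D)=\Gamma(D)E(F),\qquad\|\Gamma(D)\|\leqslant C_0\|D\|_{\mathfrak A},
\end{equation}
with an absolute constant $C_0$.

Let $\psi$ be smooth with support in $\{|z|<1/16\}$, and put $\psi_k(z)=\psi(2^kz)$. We claim that for every finite set $I$ of nonnegative integers
\begin{equation}\label{loc}
\Bigl\|\sum_{k\in I}2^k\psi_k\circ D\Bigr\|\leqslant9\|\widehat\psi\|_{L^1}\,\varkappa,
\qquad \varkappa=\sup_{\mu\in F}\sum_{k\in I}2^k\|P_kDP_k\|.
\end{equation}
For each $k\in I$, consider the half-open dyadic squares $Q$ of side $2^{-k-4}$ that meet $F$. Let $3Q$ be the union of $Q$ and its eight neighbours, and put $w_Q=2^k\|E(3Q)DE(Q)\|$. Since $\|\widehat{\psi_k}\|_{L^1}=\|\widehat\psi\|_{L^1}$, Proposition 4 gives
$$
\sum_{k\in I}2^k|((\psi_k\circ D)x,y)|\leqslant\|\widehat\psi\|_{L^1}\sum_Qw_Q\,e_x(3Q)^{1/2}e_y(3Q)^{1/2},
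$$
where $Q$ runs over all these squares. By the Cauchy--Schwarz inequality, it suffices to show that $\sum_Qw_Q1_{3Q}(\lambda)\leqslant9\varkappa$ for all $\lambda$.

Fix $\lambda$, and let $\mu$ be a point of $F$ nearest to $\lambda$. For each $k$, at most nine of the squares $3Q$ contain $\lambda$. Each of them meets $F$ and has diameter less than $2^{-k-1}$, so it lies in $B_k(\mu)$. For these squares $w_Q\leqslant2^k\|P_k(\mu)DP_k(\mu)\|$. This proves \eqref{loc}.

Fix a smooth $\varphi$ with support in $\{|z|<1/16\}$ that equals $1$ for $|z|\leqslant1/32$. Let $\psi(z)=(\varphi(z)-\varphi(2z))/z$, and define
$$
\Gamma(D)=\sum_{k\geqslant0}2^k\psi_k\circ D .
$$
Since $2^k\|P_kDP_k\|\leqslant\rho_k(D,\mu)$, this series converges in norm by \eqref{loc} and the regularity of $D$. So $\Gamma(D)$ is compact and satisfies the last two relations in \eqref{Gamma}. By Proposition 4, the commutator of $N$ with the sum of the first $n$ terms is $D-\varphi_n\circ D$. Estimate \eqref{loc}, applied to $\varphi$ with $I=\{n\}$, shows that $\|\varphi_n\circ D\|=O(2^{-n})$. This gives the first relation in \eqref{Gamma}.

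Next we prove that for every operator $L$
\begin{equation}\label{prod}
\rho_k(L\Gamma(D),\mu)\leqslant C_1\,\rho_k(L,\mu)\,\|D\|_{\mathfrak A},\qquad\mu\in F,
\end{equation}
where $C_1=3C_0+4$. Put $\Delta_i=P_i-P_{i+1}$. For $l\geqslant i+2$ the operator $Y=\Delta_i\Gamma(D)P_l$ satisfies
$$
(N-\mu)Y-Y(N-\mu)=\Delta_iDP_l .
$$
The first term on the left has norm at least $2^{-i-1}\|Y\|$, and the second has norm at most $2^{-i-2}\|Y\|$. Hence $\|Y\|\leqslant2^{i+2}\|P_iDP_l\|$. With $l'=\max\{l-1,0\}$ we have $1=P_{l'}+\sum_{0\leqslant i\leqslant l-2}\Delta_i$, and therefore
$$
\|P_kL\Gamma(D)P_l\|\leqslant\|P_kLP_{l'}\|\,\|\Gamma(D)\|+4\sum_{i\geqslant0}2^i\|P_kLP_i\|\,\|P_iDP_l\|.
$$
Multiplying by $2^{(k+l)/2}$ and summing over $l$ gives \eqref{prod}.

By \eqref{prod}, if $L$ is regular on $F$ and $[L]_\mu\leqslant1/(2C_1)$ on $F$, then $D\mapsto L\Gamma(D)$ maps $\mathfrak A$ into itself with norm at most $1/2$. In this case the map $D\mapsto D+L\Gamma(D)$ is invertible in $\mathfrak A$.
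\smallskip

{\it Step 6.} Let $K=\sum s_i(\cdot,v_i)u_i\in\Sch_{p,1}$ and $0<\varepsilon<1$. Write $K=K'+K''$, where $K'$ is the sum of the first $n$ terms. Since $\|K''\|_{p,1}\to0$ as $n\to\infty$, estimate \eqref{dini} allows us to fix $n$ so that
$$
\nu\{\mu:\ [K'']_\mu>1/(2C_1)\}<\varepsilon/2 .
$$
Put $L_0=K''$ and $L_i=(\cdot,h)u_i$ for $1\leqslant i\leqslant n$. By \eqref{dini} and Egorov's theorem, there is a compact set $F\subset\supp\nu$ with $\nu(F)>1-\varepsilon$ on which all the $L_i$ are regular and $[K'']_\mu\leqslant1/(2C_1)$. By Step 5 the equations
$$
D_i+K''\Gamma(D_i)=L_iE(F),\qquad 0\leqslant i\leqslant n,
$$
have solutions $D_i\in\mathfrak A$. Set $Z_0=E(F)-\Gamma(D_0)$ and $Z_i=-\Gamma(D_i)$ for $i\geqslant1$. By \eqref{Gamma},
\begin{equation}\label{Z}
(N+K'')Z_0=Z_0N,\qquad (N+K'')Z_i=Z_iN-L_iE(F),\quad 1\leqslant i\leqslant n.
\end{equation}

It remains to take the finite-rank part $K'$ into account. Define functions $t_{il}\in L^2(F,\nu)$ by
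$$
s_i(Z_lJf,v_i)=\int ft_{il}\,d\nu,\qquad f\in L^2(F,\nu).
$$
By Proposition 2 there are measurable functions $c_0,\dots,c_n$ on $F$ such that
$$
\sum_{l=0}^nt_{il}c_l=c_i\quad(1\leqslant i\leqslant n),\qquad\sum_{l=0}^n|c_l|^2=1 .
$$
Put $Xf=\sum_{l=0}^nZ_lJ(c_lf)$. This is a bounded operator from $L^2(F,\nu)$ to $H$, and
\begin{equation}\label{comp}
Xf=J(c_0f)+\Theta f,\qquad\text{where $\Theta$ is compact}.
\end{equation}
By the choice of the $c_l$,
\begin{equation}\label{coef2}
s_i(Xf,v_i)=\int fc_i\,d\nu,\qquad 1\leqslant i\leqslant n.
\end{equation}
Since $L_iJ(c_if)=\bigl(\int fc_i\,d\nu\bigr)u_i$, relations \eqref{Z} and \eqref{coef2} give
$$
(N+K'')Xf=X(\mu f)-K'Xf .
$$
In other words, $AXf=X(\mu f)$.

Suppose that $X$ vanishes on $L^2(\delta,\nu)$ for some $\delta\subset F$. By \eqref{coef2}, $c_1=\dots=c_n=0$ and $|c_0|=1$ almost everywhere on $\delta$. By \eqref{comp}, the isometry $f\mapsto J(c_0f)$ is then compact on $L^2(\delta,\nu)$. Since $\nu$ has no atoms, $\nu(\delta)=0$. Thus the restriction of $X$ to $L^\infty(F,\nu)$ is an eigenoperator of $A$, and Theorem 2 is proved.
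\smallskip

{\it Step 7.} Finally, let $A$ be normal and $p=2$. Let $\mathcal L$ be the set of $x\in H_{ac}(N)$ for which the limit \eqref{wave} exists for all sequences $\{\omega_m\}$ as in Theorem 3 and does not depend on the sequence. It is a closed subspace, because the operators $\omega_m(A)^*\omega_m(N)$ are unitary.

Take a unit vector $h\in H_{ac}(N)$ for which $\nu=e_h$ has a bounded density. For a given $\varepsilon$, let $F$ and $X$ be as in Step 6. By the Fuglede--Putnam theorem, $g(A)Xf=X(gf)$ for all bounded Borel functions $g$. Together with \eqref{comp}, this shows that $X^*X-|c_0|^2$ is a compact self-adjoint operator commuting with multiplication by $\mu$. Multiplication by $\mu$ has no eigenvalues, so $X^*X=|c_0|^2$. By property ({\it c}), $c_0\neq0$ almost everywhere on $F$.

Let $f\in L^2(F,\nu)$. Then $Jf\in H_{ac}(N)$, so $\omega_mf\to0$ weakly in $L^2(F,\nu)$. By \eqref{comp},
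$$
\|\omega_m(A)^*\omega_m(N)J(c_0f)-Xf\|=\|J(c_0\omega_mf)-X(\omega_mf)\|=\|\Theta(\omega_mf)\|\to0 .
$$
Thus $J(c_0f)\in\mathcal L$. The functions $c_0f$ are dense in $L^2(F,\nu)$, so $E(F)h=J1_F\in\mathcal L$. Since $\|h-E(F)h\|^2<\varepsilon$ and $\varepsilon$ is arbitrary, $h\in\mathcal L$. Such vectors $h$ span a dense subspace of $H_{ac}(N)$, and hence $\mathcal L=H_{ac}(N)$.

The operator $W$ is clearly isometric. Since $K=A-N$ is compact,
$$
(AW-WN)x=\lim_{m\to\infty}\omega_m(A)^*K\omega_m(N)x=0,\qquad x\in H_{ac}(N).
$$
By the Fuglede--Putnam theorem, $W$ intertwines the spectral measures, so its range lies in $H_{ac}(A)$.

By the Riemann--Lebesgue lemma, the sequence $\omega_m(z)=e^{im\re z}$ satisfies the hypothesis of Theorem 3 for both $N$ and $A$. Let $W'$ be the wave operator with the roles of $N$ and $A$ interchanged. For $y\in H_{ac}(A)$ we have $W'y\in H_{ac}(N)$ and
$$
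\|WW'y-y\|=\lim_{m\to\infty}\|W'y-\omega_m(N)^*\omega_m(A)y\|=0 .
$$
So the range of $W$ is all of $H_{ac}(A)$, and Theorem 3 is proved.

\end{document}
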